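# Learning mixtures of spherical Gaussians with arbitrary variances in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We learn any mixture $\sum_{j\le k}w_jN(\mu_j,v_jI_d)$ to total variation distance $\varepsilon$ in time $\mathrm{poly}(d,k,1/\varepsilon)$, with no assumption on the weights, means or variances. Polynomial time was previously known when all the variances are equal. The algorithm tolerates any fraction of mean-shift outliers. It also gives polynomial-time list-decodable mean estimation under mean-shift contamination, with error $O(\sqrt{\log(1/\alpha)})$ when an $\alpha$ fraction of the data are inliers. The main tool extends the reweighted dimension reduction of Diakonikolas, Iakovidis, Kane and Pittas from Gaussian vectors to high-degree polynomial features.

## 1. Introduction

Write $\gamma_{m,v}$ for the density of $N(m,vI_d)$. We receive samples from
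$$f=\sum_{j=1}^k w_j\gamma_{\mu_j,v_j}\tag{1}$$
and want a density close to $f$ in total variation. It is known that $\tilde O(kd/\varepsilon^2)$ samples suffice [ABH+18]. The question is whether polynomial time suffices.

### Previous results

*Equal variances.* Diakonikolas and Kane [DK20] gave running time $\mathrm{poly}(d)(k/\varepsilon)^{O(\log^2k)}$. Gatmiry, Kelner and Lee [GKL24] gave a different quasi-polynomial algorithm. Building on Liu and Li [LL22], Diakonikolas and Kane [DK24] obtained polynomial time when all means lie in a ball of radius $O(\sqrt{\log k})$. The best result is the recent one of Do and Dao [DD26]: a polynomial-time improper learner for arbitrary means and weights and one common, possibly unknown, variance.

*Unequal variances.* To our knowledge, all earlier high-dimensional algorithms without separation or non-degeneracy assumptions take time at least exponential in $k$ [FOS06, MV10, BDJ+22]. For general covariance matrices, statistical query (SQ) algorithms cannot run in time $\mathrm{poly}(d,k)$ [DKS17].

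*Mean-shift contamination.* Here an $\alpha$ fraction of the samples come from $N(\mu,I)$, and the rest come from Gaussians $N(z,I)$ with arbitrary centres $z$. Diakonikolas, Iakovidis, Kane and Pittas [DIKP25] estimate $\mu$ efficiently when the inliers are a majority. For small $\alpha$ one must output a list of candidates.

Algorithms for adversarial outliers achieve error $\alpha^{-c}$ in polynomial time for each fixed $c>0$, and polylogarithmic error in quasi-polynomial time [DKS18, KSS18]. If the entire distribution is a $k$-mixture with equal variances, [DD26] find a list with error $O(\sqrt{\log(dk/\alpha)})$ in time polynomial in $k$ and the other parameters.

### New results

**Theorem 1.** Given $d,k,\varepsilon,\delta$ and samples from any mixture (1), an algorithm running in time $\mathrm{poly}(d,k,1/\varepsilon,\log(1/\delta))$ outputs a density $\hat f$ such that $d_{TV}(f,\hat f)\le\varepsilon$ with probability at least $1-\delta$. The density $\hat f$ can be evaluated in polynomial time and sampled in expected polynomial time.

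Let $\mathrm{Fid}(f,g)=(\int\sqrt{fg})^2$. Since $d_{TV}\le\sqrt{1-\mathrm{Fid}}$, Theorem 1 follows from the case $\beta=1$ of the next theorem, applied with accuracy $\varepsilon^2$.

**Theorem 2.** Suppose instead that the samples come from
$$p=\beta f+(1-\beta)\int\gamma_{z,v_{\max}}\,dP(z),\qquad v_{\max}=\max_jv_j,$$
where $\beta\in(0,1]$ and the probability measure $P$ on $\mathbb R^d$ are arbitrary and unknown. With the same inputs, running time, success probability and type of output, one can guarantee $\mathrm{Fid}(f,\hat f)\ge\beta-\varepsilon$.

The value $\beta$ is optimal whenever $1/\beta$ is an integer. To see this, let $p$ be a uniform mixture of $1/\beta$ far-apart unit Gaussians. Any of them could be $f$. Their square roots are almost orthonormal, so their fidelities with any one density sum to at most $1+o(1)$.

**Theorem 3.** Given $\alpha$ and samples from $\alpha\gamma_{\mu,1}+(1-\alpha)\int\gamma_{z,1}\,dP(z)$, with $P$ arbitrary, an algorithm running in time $\mathrm{poly}(d,1/\alpha)$ outputs $\lceil8/\alpha\rceil$ points. With probability at least $0.95$, one of them is within $6\sqrt{\log(50/\alpha)}$ of $\mu$.

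For adversarial outliers, SQ algorithms cannot achieve this guarantee in polynomial time [DKS18].

We count real arithmetic operations, and treat elementary functions, Gaussian and uniform sampling, and symmetric eigendecomposition as primitives. The learner is improper, meaning that $\hat f$ need not be a Gaussian mixture. The exponents are large absolute constants, which we have not optimized.

### The idea

The implicit moment methods of [LL22, DK24] use the fact that the moment matrices of the means have rank at most $k$. Unequal variances destroy this structure. Relative to a chosen component, a wider component is a location mixture over a full $d$-dimensional cloud of means. A narrower component is not a location mixture at all.

We remove the narrower components with a distance test and treat the wider ones as mean-shift outliers. We then use the key idea of [DIKP25]. In dimension $n$, they reweight samples so that the second moment matrix of the latent means is positive semidefinite, retains the inlier term, and has trace about $\sqrt n$, whatever the outliers are. Its top eigenvectors span a space of dimension roughly $\sqrt n$ that nearly contains the inlier mean, and the step can be repeated.

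Their weight $e^{-c\|x\|^2/\sqrt n}$ is specific to Gaussian vectors. Lemma 5 obtains the same square-root trace bound for nonlinear features, using reverse hypercontractivity. Applying it one coordinate at a time gives a function space of polynomial dimension that nearly contains $\sqrt{\gamma_{\mu_j,v_j}}$. We then fit a mixture of squares of such functions by maximum likelihood.

Several other ingredients are borrowed:

- Growing and compressing implicit subspaces comes from [LL22, DK24]. Our representation is a tensor train [Ose11].
- Splitting a sample into independent noisy views is data fission [LDWR23], also used in [DD26].
- Separating variances by distances is in the spirit of [AK05].
- Refining centres by denoising at decreasing noise levels follows [GKL24].
- The fitting step combines sum-of-squares density models [MBR20] with the optimality condition for mixture likelihoods [Lin83].

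## 2. Preliminaries

Logarithms are natural, $\gamma=\gamma_{0,1}$, and $\xi,\xi',\xi_i$ denote fresh standard Gaussian vectors. Every subroutine uses fresh samples and obeys its time and size bounds even when its hypotheses fail.

### Standard facts

**(F1)** The orthonormal Hermite polynomials $h_a$, $a\in\mathbb N^d$, satisfy $e^{\langle u,x\rangle-\|u\|^2/2}=\sum_a u^ah_a(x)/\sqrt{a!}$ and $\mathbb E\,h_a(u+\xi)=u^a/\sqrt{a!}$.

**(F2)** *Hypercontractivity* [OD14]. If $Q$ is a polynomial of degree at most $j$, then $\mathbb E\,Q(\xi)^4\le9^j(\mathbb E\,Q(\xi)^2)^2$.

**(F3)** *Reverse hypercontractivity* [Bor82]. Let $T_\rho\varphi(x)=\mathbb E\,\varphi(\rho x+\sqrt{1-\rho^2}\,\xi)$. For bounded $\varphi\ge0$ and exponents $q<p<1$ with $\rho^2\le(1-p)/(1-q)$, we have $\|T_\rho\varphi\|_q\ge\|\varphi\|_p$ under the standard Gaussian measure. Taking $p=1/2$, $q=-1/2$ and $\rho=1/\sqrt3$ gives
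$$\mathbb E\,(T_\rho\varphi)^{-1/2}\le1/\mathbb E\sqrt\varphi .$$

**(F4)** Take two jointly Gaussian standard vectors in $\mathbb R^d$ with cross-covariance $\varrho I$. Their likelihood ratio with respect to an independent pair has second moment $(1-\varrho^2)^{-d}$ under the independent law.

**(F5)** If $W\sim N(a,\omega I_d)$, then $\big|\|W\|-\sqrt{\|a\|^2+\omega d}\big|\le\sqrt\omega(1+u)$ except with probability $2e^{-u^2/2}$. This follows from Lipschitz concentration and $\mathrm{Var}\|W\|\le\omega$.

**(F6)** *Relative de Bruijn identity* (see [Ver10]). For densities $a,g$ with sub-Gaussian tails, put $a_t=a*\gamma_{0,t}$ and $g_t=g*\gamma_{0,t}$. For $t>0$,
$$\frac{d}{dt}\mathrm{KL}(a_t\|g_t)=-\frac12\int a_t\,\|\nabla\log a_t-\nabla\log g_t\|^2 .$$

### Targets

Let $p=\int\gamma_{m,v}\,d\pi(m,v)$ for a probability measure $\pi$. We call $\gamma_{\mu,v}$ an **$(\alpha,k)$-target** in $p$ if

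- $\pi(\{(\mu,v)\})\ge\alpha$, and
- the part of $\pi$ with variance less than $v$ is supported on at most $k$ points.

This property is preserved by translating the data, rescaling it, or adding independent spherical Gaussian noise.

### Frames

A **frame** is a vector $\psi$ of functions that are orthonormal in $L^2(\mathbb R^d)$, given in the form
$$\psi(x)=\sqrt{\gamma_{c,s}(x)}\;A_d(x_d)\cdots A_1(x_1).$$
Each $A_t$ is a matrix of univariate polynomials of degree at most $D$, and $A_1$ has one column.

A **dictionary** is a list of frames. Its **squares** are the probability densities $\langle u,\psi\rangle^2$, where $\psi$ is one of its frames and $\|u\|=1$. A dictionary **$\eta$-captures** a density $a$ if $\sqrt a$ is within $L^2$ distance $\eta$ of the span of one of its frames.

Squares are easy to compute with. We have $\int\langle u,\psi\rangle^2\prod_t\kappa_t(x_t)\,dx=u^\top M_du$, where $M_0=1$ and
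$$M_t=\int A_tM_{t-1}A_t^\top\,\kappa_t\;dN(c_t,s).$$
So Gaussian convolutions of squares, and their gradients, can be computed in time polynomial in the description size.

Integrating out the last coordinates in the same way gives the conditional density of $x_t$ given $x_1,\dots,x_{t-1}$. After standardization, this is the $N(0,1)$ density times a sum of squares of polynomials of degree at most $D$. That sum is at most $\sum_{i\le D}h_i^2\le2^D\sum_{i\ge0}2^{-i}h_i^2$. By Mehler's formula, the conditional density is therefore at most $2^{D+1}$ times the $N(0,3)$ density. Rejection sampling needs $2^{D+1}$ expected trials per coordinate, and $D$ will always be logarithmic in the parameters.

## 3. Reweighted dimension reduction

In this section $\gamma_{\mu,1}$ is an $(\alpha,k)$-target in $p$. Fix an integer $H\ge\max(100,k,1/\alpha)$, and put
$$\Lambda=\log H,\qquad b=600,\qquad\tau=\min\{1,b\sqrt{\Lambda/d}\},\qquad v_0=1-\tau .$$
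Call a component **thin** if its variance is below $v_0$. There are at most $k$ thin components. We write $\Pr_*$ and $\mathbb E_*$ for conditioning on the sample coming from the target.

### Five views of one sample

Let $\Sigma=\mathrm{diag}(2,b,b,b,b)$. From $X\sim p$, form the views $X_i=X+N_i$ for $i=0,\dots,4$. Here $(N_0,\dots,N_4)$ is independent centred Gaussian noise with covariance $(\Sigma-v_0\mathbf 1\mathbf 1^\top)\otimes I_d$. This matrix is positive semidefinite because $v_0(1/2+4/b)\le1$.

Given the component $(m,v)$, each view has mean $m$, and the joint covariance is $(\Sigma+(v-v_0)\mathbf 1\mathbf 1^\top)\otimes I_d$. For a component that is not thin, the views can therefore be generated in two steps:

1. Draw a latent point $M\sim N(m,(v-v_0)I)$.
2. Draw $X_0\sim N(M,2I)$ and $X_1,\dots,X_4\sim N(M,bI)$ **independently**.

For $i\ge1$ put $Y_i=X_i+\sqrt{2b}\,\xi_i$. Under $\Pr_*$ we have $Y_i\sim N(\mu,SI)$ with $S=3b+\tau$, and distinct $Y_i$ have correlation $\varrho=\tau/S$. Since $\varrho^2\le1/2$ and $\varrho^2d\le\Lambda/9$,
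$$(1-\varrho^2)^{-d/2}\le H^{1/9}.\tag{2}$$

### Removing thin components

**Lemma 4.** In time $\mathrm{poly}(H,d)$ one can construct a function $B:\mathbb R^d\to\{0,1\}$, computable in time $\mathrm{poly}(H,d)$, which with probability at least $\alpha/2$ satisfies
$$\Pr\nolimits_*[B(X_0)=0]\le H^{-21},\qquad\Pr[B(X_0)=1\text{ and the component is thin}]\le H^{-21}.\tag{3}$$

*Proof.* If $\tau=1$, no component is thin and we take $B\equiv1$. Otherwise $\tau\sqrt d=600\sqrt\Lambda$. Put $\kappa=25\sqrt\Lambda$. For $\omega\le5$, the deviation in (F5) is at most $\kappa$ except with probability $2H^{-50}$.

Draw a point $z_*$ and a set $Z$ of $H^{23}$ further points, independently from the law of $X_0$. Define
$$B(x)=1\iff\|x-z\|\ge\|z_*-z\|-2\kappa\ \text{ for all }z\in Z.$$
Condition on $z_*$ coming from the target, which has probability at least $\alpha$. We bound the two probabilities in (3) on average over $z_*$ and $Z$.

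Suppose $X_0$ comes from the target. For each fixed $z$, both $X_0-z$ and $z_*-z$ have law $N(\mu-z,(2+\tau)I)$. By (F5) and a union bound, $B(X_0)=0$ with probability at most $4H^{-27}$.

Now let $\pi_j$ be the weights of the thin components. The probability that $X_0$ comes from a thin component not represented in $Z$ is at most $\sum_j\pi_je^{-\pi_j|Z|}\le k/|Z|\le H^{-22}$.

If $X_0$ comes from a thin component that is represented, let $z$ be the first point of $Z$ from that component. Both points have variance $\omega=2+v-v_0<2$. Except with probability $4H^{-50}$,
$$\|X_0-z\|\le\sqrt{2\omega d}+\kappa,\qquad\|z_*-z\|\ge\sqrt{(2+\tau+\omega)d}-\kappa .$$
The two square roots differ by at least $\tau\sqrt d/5=120\sqrt\Lambda>4\kappa$, so $B(X_0)=0$.

Both averages are thus at most $2H^{-22}$. By Markov's inequality, (3) holds with conditional probability at least $1-4/H\ge1/2$. ∎

### The square-root trace bound

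The next lemma assumes nothing about how the features behave on the other components.

**Lemma 5.** Suppose $B$ satisfies (3). Let $\Phi:\mathbb R^d\to\mathbb R^n$, with $n\le H^{14}$, satisfy
$$\mathbb E_*\,\Phi(Y_1)\Phi(Y_1)^\top\preceq HI,\qquad\mathbb E_*\langle\Phi(Y_3),\Phi(Y_4)\rangle^2\le H^2n.\tag{4}$$
Using $\mathrm{poly}(H,d)$ samples, operations and evaluations of $\Phi$, one can find a subspace $W\subseteq\mathbb R^n$ of dimension at most $r=\lceil H^6\sqrt n\rceil$ such that, with probability at least $1-H^{-2}$,
$$\mathrm{dist}\big(\mathbb E_*\Phi(Y_1),W\big)\le5/H.$$

*Proof.* If $r\ge n$, take $W=\mathbb R^n$. Otherwise put $T=H^2\sqrt n\le H^9$ and $\theta=H^3\sqrt n$. Let $\bar\Phi=\Phi\cdot\mathbf 1[\|\Phi\|\le T]$, and define
$$R(x,x')=\mathbb E\big\langle\bar\Phi(x+\sqrt{2b}\,\xi),\,\bar\Phi(x'+\sqrt{2b}\,\xi')\big\rangle^2 .$$

*The algorithm.* For each sample, estimate $R(X_3,X_4)$ by an average $\hat R$ over $T^6$ independent pairs $(\xi,\xi')$. Set $C=\mathbf 1[\hat R\le\theta^2]$. Let $\hat A$ be the symmetrized average, over $H^{44}$ samples, of
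$$B(X_0)\,C\;\bar\Phi(Y_1)\bar\Phi(Y_2)^\top.\tag{5}$$
Output the span $W$ of the top $r$ eigenvectors of $\hat A$.

*The population matrix.* For components that are not thin, put
$$\phi(M)=\mathbb E[\bar\Phi(Y_1)\mid M],\qquad w(M)=\Pr[B(X_0)C=1\mid M].$$
By conditional independence, these components contribute
$$A=\mathbb E\big[\mathbf 1_{\text{not thin}}\,w(M)\,\phi(M)\phi(M)^\top\big]\succeq0$$
to the expectation of (5). By (3), thin components contribute a matrix of norm at most $T^2H^{-21}\le H^{-3}$.

The matrix (5) has Frobenius norm at most $H^{18}$. So the mean squared sampling error is at most $H^{-8}$, and with probability at least $1-H^{-2}$,
$$\|\hat A-A\|_{\mathrm{op}}\le2H^{-3}.\tag{6}$$

*The trace is small.* We claim that, for **every** $M\in\mathbb R^d$,
$$w(M)\,\|\phi(M)\|^2\le3\theta.\tag{7}$$
We may assume $\phi(M)\neq0$. On $\mathbb R^{2d}$ define
$$\varphi(z,z')=\big\langle\bar\Phi(M+\sqrt{3b}\,z),\,\bar\Phi(M+\sqrt{3b}\,z')\big\rangle^2 .$$
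For independent standard Gaussians $z,z'$, the inner product has mean $\|\phi(M)\|^2$. Hence $\mathbb E\sqrt\varphi\ge\|\phi(M)\|^2$. Also
$$T_{1/\sqrt3}\,\varphi(z,z')=R(M+\sqrt b\,z,\,M+\sqrt b\,z').$$
Write $R=R(X_3,X_4)$. By Markov's inequality and (F3),
$$\Pr[R\le4\theta^2\mid M]\le2\theta\,\mathbb E[R^{-1/2}\mid M]\le2\theta/\|\phi(M)\|^2 .$$
Given $X_3,X_4$, the estimate $\hat R$ averages $T^6$ independent variables in $[0,T^4]$ with mean $R$. Its variance is at most $R/T^2$. If $R>4\theta^2$, Chebyshev's inequality gives
$$\Pr[\hat R\le\theta^2\mid X_3,X_4]\le\frac{16}{9RT^2}\le T^{-2}.$$
Thus $w(M)\le2\theta/\|\phi(M)\|^2+T^{-2}$. Since $\|\phi(M)\|\le T$, this proves (7).

It follows that $\mathrm{tr}\,A\le3\theta$, so $\lambda_{r+1}(A)\le3\theta/r\le3H^{-3}$. By (6) and Weyl's inequality, every unit vector $u\perp W$ satisfies
$$u^\top Au\le7H^{-3}.\tag{8}$$

*The target survives.* Let
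$$\tilde\phi=\mathbb E_*[w(M)\phi(M)]=\mathbb E_*[B(X_0)\,C\,\bar\Phi(Y_1)].$$
Since $w\ge w^2$, Jensen's inequality gives $A\succeq\alpha\tilde\phi\tilde\phi^\top$. With $\alpha\ge1/H$ and (8), we get $\mathrm{dist}(\tilde\phi,W)\le\sqrt7/H$.

By (4) and Markov's inequality, $\Pr_*[C=0]\le H^{-4}$ and $\Pr_*[\|\Phi(Y_1)\|>T]\le H^{-3}$. Together with (3), this shows that $B(X_0)C\bar\Phi(Y_1)=\Phi(Y_1)$ outside an event of $\Pr_*$-probability at most $3H^{-3}$. Cauchy–Schwarz in each direction gives
$$\|\tilde\phi-\mathbb E_*\Phi(Y_1)\|\le\sqrt{H\cdot3H^{-3}}=\sqrt3/H.$$
Finally, $\sqrt7+\sqrt3<5$. ∎

## 4. Capturing a target near the origin

**Proposition 6.** Let $L\ge3$ be an integer with $d,k,1/\alpha\le e^L$. Suppose that $\gamma_{\mu,1}$ is an $(\alpha,k)$-target in $p$ and that $\|\mu\|^2\le L$. In time $e^{O(L)}$ one can construct a dictionary, with degree bound $D=3L$, that $e^{-L}$-captures $\gamma_{\mu,1}$ with probability at least $1-e^{-L}$.

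*Proof.* Put $K=(3b)^De^L$ and $H=\lceil9^DK^2\rceil=e^{O(L)}$. We construct one frame that succeeds with probability at least $\alpha/4$. The dictionary consists of $\lceil4L/\alpha\rceil$ independent repetitions. Construct $B$ by Lemma 4, and suppose that (3) holds.

Norms of polynomials are taken in $L^2(\gamma)$. For $0\le t\le d$ define
$$E_{t,j}=\sum_{a\in\mathbb N^t,\ |a|=j}\frac{(\mu_{1:t}/2)^a}{\sqrt{a!}}\,h_a(x_1,\dots,x_t).$$
By (F1),
$$\sqrt{\gamma_{\mu,1}}=\sqrt\gamma\;e^{-\|\mu\|^2/8}\sum_{j\ge0}E_{d,j},\qquad\|E_{d,j}\|^2=\frac{(\|\mu\|^2/4)^j}{j!}.\tag{9}$$
Writing $\mu_t$ for the $t$-th coordinate of $\mu$, we also have
$$E_{t,j}=\sum_{i=0}^j\frac{(\mu_t/2)^i}{\sqrt{i!}}\,E_{t-1,j-i}\,h_i(x_t).\tag{10}$$

*The construction.* For $j\le D$ we build subspaces $W_{t,j}\subseteq\mathrm{span}\{h_a:a\in\mathbb N^t,|a|=j\}$. Each has dimension at most $H^{13}$ and comes with an orthonormal basis. Start with $W_{0,0}=\mathbb R$ and $W_{0,j}=0$ for $j>0$. At step $t$, form the orthogonal sum
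$$U_{t,j}=\bigoplus_{i=0}^jW_{t-1,j-i}\cdot h_i(x_t).$$
Its product basis $Q_1,\dots,Q_n$ is orthonormal, and $n\le(D+1)H^{13}\le H^{14}$. Define
$$\Phi(y)=(\sqrt S/2)^j\,\big(Q_1(y/\sqrt S),\dots,Q_n(y/\sqrt S)\big).$$
By (F1), $\mathbb E_*\Phi(Y_1)=(\langle Q_i,E_{t,j}\rangle)_{i\le n}$. These are the coordinates of the projection of $E_{t,j}$ onto $U_{t,j}$.

Apply Lemma 5, and let $W_{t,j}\subseteq U_{t,j}$ be the subspace corresponding to its output. Its dimension is at most $H^6\sqrt{H^{14}}=H^{13}$, as required.

Let $\mathbf w_t$ be the vector listing the bases of $W_{t,0},\dots,W_{t,D}$. By construction, $\mathbf w_t=A_t(x_t)\mathbf w_{t-1}$ for an explicit matrix $A_t$ of polynomials of degree at most $D$. So each $\Phi$ can be evaluated in time $e^{O(L)}$, and $\sqrt\gamma\,\mathbf w_d$ is a frame. This frame is the output.

*Checking (4).* Let $Q$ be a polynomial of degree $j$ and norm one. By Cauchy–Schwarz and (F2),
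$$\mathbb E\,Q(a+\xi)^2=\mathbb E\big[Q(\xi)^2e^{\langle a,\xi\rangle-\|a\|^2/2}\big]\le3^je^{\|a\|^2/2}.$$
Taking $a=\mu/\sqrt S$ gives
$$\mathbb E_*\Phi(Y_1)\Phi(Y_1)^\top\preceq(3S/4)^je^LI\preceq KI\preceq HI.$$
If $Y_3$ and $Y_4$ were independent, $\langle\Phi(Y_3),\Phi(Y_4)\rangle$ would therefore have second moment at most $K^2n$. It is a polynomial of degree at most $2D$. Change measure to the independent pair and apply Cauchy–Schwarz, (F4), (2) and (F2). This gives
$$\mathbb E_*\langle\Phi(Y_3),\Phi(Y_4)\rangle^2\le H^{1/9}\,9^DK^2n\le H^2n .$$

*The error.* All $d(D+1)$ calls to Lemma 5 succeed with probability at least $1-d(D+1)H^{-2}\ge1/2$. Assume they do, and put $\Delta_t=\sum_{j\le D}\mathrm{dist}(E_{t,j},W_{t,j})^2$. By (10) and orthogonality,
$$\mathrm{dist}(E_{t,j},U_{t,j})^2=\sum_{i\le j}\frac{(\mu_t^2/4)^i}{i!}\,\mathrm{dist}(E_{t-1,j-i},W_{t-1,j-i})^2 .$$
Pythagoras' theorem now gives $\Delta_t\le e^{\mu_t^2/4}\Delta_{t-1}+25(D+1)/H^2$. Since $\Delta_0=0$,
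$$e^{-\|\mu\|^2/4}\Delta_d\le25d(D+1)/H^2\le e^{-2L}/2.$$
By (9), the degrees above $D$ contribute squared error
$$\Pr[\mathrm{Poisson}(\|\mu\|^2/4)>D]\le e^{-D+(e-1)L/4}\le e^{-2L}/2 .$$
Thus $\sqrt{\gamma_{\mu,1}}$ is within $e^{-L}$ of the span of the frame. ∎

## 5. Fitting a mixture of squares

The next lemma finds an approximate maximizer of the likelihood. Its conclusion bounds the integral of a nonnegative function, so we can later discard the outliers' contribution.

**Lemma 7.** Given a dictionary, $0<\eta\le1/3$, and samples from any density $p$, one can find a convex combination $\hat f$ of squares such that, with probability at least $1-\delta$,
$$\int p\,q/\hat f\le1+5\eta\quad\text{for every square }q.$$
The running time is polynomial in the size of the dictionary, $1/\eta$ and $\log(1/\delta)$.

*Proof.* Suppose the frames contain $n$ functions in total, and let $f_0$ be the average of their squares. Then $f_0>0$ almost everywhere, and every square is at most $nf_0$.

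We maintain a convex combination $g$ of squares with $g\ge\eta f_0$, starting from $g=f_0$. Put $\Gamma=n/\eta$.

For each frame $\psi$, the matrix $\psi\psi^\top/g$ has Frobenius norm at most $\Gamma$. Estimate its expectation under $p$ to operator norm $\eta$, using Hoeffding's inequality entrywise. If every estimate has top eigenvalue at most $1+4\eta$, output $g$. The conclusion then holds.

Otherwise, a top eigenvector gives a square $q$ with $\mathbb E_p[q/g]\ge1+3\eta$. The density $q'=(1-\eta)q+\eta f_0$ satisfies $\mathbb E_p[q'/g]\ge1+\eta$ and $0\le q'/g\le\Gamma$. Replace $g$ by $(1-\lambda)g+\lambda q'$, where $\lambda=\eta/(2\Gamma^2)$.

Since $\log(1+x)\ge x-x^2$ for $x\ge-1/2$, this update increases $\mathbb E_p\log(g/f_0)$ by at least $\lambda\eta-\lambda^2\Gamma^2=\eta^2/(4\Gamma^2)$. That quantity starts at $0$ and never exceeds $\log n$. So there are at most $4\Gamma^2\eta^{-2}\log n$ updates, and we impose this as a cap. A union bound over the estimates completes the proof. ∎

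## 6. Locating the target

We now remove the assumption that $\mu$ is near the origin.

**Proposition 8.** Suppose that $\gamma_{\mu,1}$ is an $(\alpha,k)$-target in $p$, and let $\eta\in(0,1)$. In time $\mathrm{poly}(d,k,1/\alpha,1/\eta)$ one can construct a dictionary and a list of $\lceil8/\alpha\rceil$ points. With probability at least $0.95$, the dictionary $\eta$-captures $\gamma_{\mu,1}$ and the list contains a point within $6\sqrt{\log(50/\alpha)}$ of $\mu$.

Theorem 3 is the case $k=1$, $\eta=1/2$.

*Proof.* Put
$$\ell=\log(50/\alpha),\qquad L=\lceil72\ell+\log(dk/\eta)\rceil,\qquad J=\lceil2L/\alpha\rceil .$$
Note that $2J\le e^L$. For $s\ge1$, let $p_s$ be the law of $X+\sqrt{s-1}\,\xi$, where $X\sim p$. Then $\gamma_{\mu,s}$ is an $(\alpha,k)$-target in $p_s$.

Let $s_0$ be the least power of two that is at least $d$. We run rounds $s=s_0,s_0/2,\dots,1$ with the following invariant.

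> At the start of round $s$ we have a list $\mathcal C$ of $J$ points, and some $c_*\in\mathcal C$ satisfies $\|c_*-\mu\|^2\le72\ell s$.

Initially $\mathcal C$ consists of $J$ samples from $p$. Each is within $\sqrt{2d}$ of $\mu$ with probability at least $\alpha/2$. So the invariant holds except with probability $e^{-L}$.

Round $s$ has three steps.

1. For each $c\in\mathcal C$, apply Proposition 6 to samples $(x-c)/\sqrt s$ with $x\sim p_s$. Transform the frames back to the original coordinates, and let $\mathcal D_s$ be their union.
2. Apply Lemma 7 to $\mathcal D_s$ and $p_s$, with accuracy $1/5$ and failure probability $e^{-L}$, obtaining $\hat f$. Put
$$g=\frac12\hat f+\frac1{2J}\sum_{c\in\mathcal C}\gamma_{c,s}.$$
3. Repeat $J$ times independently: draw $t$ uniformly from $[s,2s]$, draw $y\sim p_{s+t}$, and add
$$c'=y+(s+t)\nabla\log g_t(y)$$
to the next list. Here $g_t=g*\gamma_{0,t}$, which is computable by Section 2.

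Write $a=\gamma_{\mu,s}$. Since $\|c_*-\mu\|^2/s\le L$, the dictionary $\mathcal D_s$ captures $a$ to accuracy $e^{-L}$, except with probability $e^{-L}$. Assume that it does and that step 2 succeeds. We claim that
$$\mathrm{KL}(a\|g)\le\ell.\tag{11}$$

Let $\chi$ be the projection of $\sqrt a$ onto the span of the capturing frame. Then $\|\chi\|_2\le1$ and $\|\chi-\sqrt a\|_2\le e^{-L}$. Lemma 7 gives $\int p_s\chi^2/\hat f\le2$.

Let $G=\{\chi^2\ge a/4\}$. Since $a\le p_s/\alpha$ and $g\ge\hat f/2$, we have $\int_Ga^2/g\le16/\alpha$. By Jensen's inequality,
$$\int_Ga\log\frac ag\le\int a\log\Big(1+\mathbf 1_G\frac ag\Big)\le\log\frac{17}\alpha .$$
Outside $G$ we have $a\le4(\chi-\sqrt a)^2$, so $\int_{G^c}a\le4e^{-2L}$. Also $\log(a/g)\le L+\log(a/\gamma_{c_*,s})$ everywhere. Under $a$, the last logarithm is Gaussian with mean in $[0,L/2]$ and variance at most $L$. Cauchy–Schwarz gives
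$$\int_{G^c}a\log\frac ag\le2e^{-L}\cdot3L\le1.$$
Since $17e<50$, this proves (11).

Now $a_t=\gamma_{\mu,s+t}$ and $\nabla\log a_t(y)=(\mu-y)/(s+t)$. Therefore
$$c'-\mu=(s+t)\big(\nabla\log g_t(y)-\nabla\log a_t(y)\big).$$
Condition on $y$ coming from the target. By (F6), the data processing inequality and (11),
$$\mathbb E\|c'-\mu\|^2\le9s^2\cdot\frac2s\big(\mathrm{KL}(a_s\|g_s)-\mathrm{KL}(a_{2s}\|g_{2s})\big)\le18\ell s .$$
So each new point satisfies $\|c'-\mu\|^2\le36\ell s$ with probability at least $\alpha/2$. This gives the invariant for $s/2$, except with probability $e^{-L}$.

Output $\mathcal D_1$ and the first $\lceil8/\alpha\rceil$ points produced in round $s=1$. There are at most $2L+2$ rounds, so the total failure probability is at most
$$e^{-L}+3(2L+2)e^{-L}+e^{-4}<0.05 .$$
The running time is $e^{O(L)}$. ∎

## 7. Proof of Theorem 2

We may assume $\beta\ge\varepsilon$, since otherwise there is nothing to prove. Put $\eta=\varepsilon/14$ and $\alpha=\varepsilon\eta/k$. Call component $j$ **heavy** if $w_j\ge\eta/k$. A heavy component has weight at least $\alpha$ in $p$. The other components have total weight at most $\eta$ in $f$.

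**Guessing the variances.** Let $N$ bound the number of samples used in Proposition 8 with these parameters, and put $\zeta=1/(4N\sqrt d)$. One trial proceeds as follows.

1. Draw $x,x'\sim p$ and set $u=\|x-x'\|^2/(2d)$.
2. For each grid value $v=(u/10)(1+\zeta)^i\le10u$, with $i=0,1,\dots$, run Proposition 8 on fresh samples divided by $\sqrt v$. Transform the resulting frames back.

The grid has $O(1/\zeta)$ points, regardless of the sizes of the true variances.

Fix a heavy component $j$. Both $x$ and $x'$ come from it with probability at least $\alpha^2$. In that case $u/v_j$ has the law of $\chi^2_d/d$. This exceeds $10$ with probability at most $0.1$, and is below $1/10$ with probability at most $(0.1e^{0.9})^{d/2}<1/2$. So with probability at least $\alpha^2/3$, some grid value satisfies $v\le v_j\le(1+\zeta)v$.

For this $v$, let $p'$ be $p$ with the variance of component $j$ changed to $v$. The outliers have variance $v_{\max}\ge v$, so $\gamma_{\mu_j,v}$ is an $(\alpha,k)$-target in $p'$.

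We have $\mathrm{KL}(\gamma_{\mu_j,v_j}\|\gamma_{\mu_j,v})\le d\zeta^2/4$. By Pinsker's inequality, $N$ samples from $p$ and $N$ samples from $p'$ are within total variation distance $N\zeta\sqrt d=1/4$. The run with this $v$ therefore satisfies the conclusion of Proposition 8 for $\gamma_{\mu_j,v}$ with probability at least $1/2$.

Squared Hellinger distance is at most KL divergence, so
$$\|\sqrt{\gamma_{\mu_j,v}}-\sqrt{\gamma_{\mu_j,v_j}}\|_2\le\zeta\sqrt d/2=1/(8N).$$
Increasing $N$ if necessary, we may assume $N\ge1/\eta$. Then one trial $(9\eta/8)$-captures $\gamma_{\mu_j,v_j}$ with probability at least $\alpha^2/6$.

Run $\lceil6\alpha^{-2}\log(2k/\delta)\rceil$ trials and pool all the frames. With probability at least $1-\delta/2$, the pooled dictionary $(9\eta/8)$-captures every heavy component.

**The final fit.** Apply Lemma 7 to this dictionary and $p$, with accuracy $\eta/2$ and failure probability $\delta/2$. Output the resulting $\hat f$.

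For each heavy $j$, let $\chi_j$ be the projection of $\sqrt{\gamma_{\mu_j,v_j}}$ onto its capturing frame. Then $\|\chi_j\|_2\le1$, and Cauchy–Schwarz gives $\|\chi_j^2-\gamma_{\mu_j,v_j}\|_1\le9\eta/4$. Put
$$q=\sum_{j\text{ heavy}}w_j\chi_j^2,\qquad m=\min(f,q).$$
Then $\int m\ge1-\|f-q\|_1\ge1-13\eta/4$. Since $f\le p/\beta$, Lemma 7 gives
$$\int\frac{m^2}{\hat f}\le\frac1\beta\int\frac{p\,q}{\hat f}\le\frac{1+5\eta/2}\beta .$$
Hölder's inequality gives $(\int m)^3\le\big(\int m^2/\hat f\big)\big(\int(m\hat f)^{1/2}\big)^2$. Since $m\le f$,
$$\mathrm{Fid}(f,\hat f)\ge\beta\,\frac{(1-13\eta/4)^3}{1+5\eta/2}\ge\beta(1-14\eta)\ge\beta-\varepsilon .$$

Every step takes time $\mathrm{poly}(d,k,1/\varepsilon,\log(1/\delta))$. The output is a mixture of polynomially many squares, each with degree bound $D=O(\log(2dk/\varepsilon))$. By Section 2, it can be evaluated and sampled within the stated bounds. This proves Theorem 2, and hence Theorem 1. ∎
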